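\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amssymb}
\usepackage{theorem}

\def\oM{{\overline{\mathcal M}}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cN{{\mathcal N}}
\def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}}
\def\cZ{{\mathcal Z}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\Aff{{\mathbb A}}
\def\EE{{\mathbb E}}
\def\Aut{{\rm Aut}}
\def\Spec{\mathop{\rm Spec}}
\def\Proj{\mathop{\rm Proj}}
\def\Hilb{{\rm Hilb}}
\def\olog{\omega_{\log}}
\def\qed{{\hfill $\diamondsuit$}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
{\theorembodyfont{\rmfamily}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
}

\title{Tautological classes are the universal classes
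of families of arbitrarily singular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study Chow and cohomology classes that can be assigned, compatibly with
base change, to all families of curves with arbitrary, possibly non-isolated,
singularities. This leads to an intrinsic description of the tautological
rings, valid in every genus and every degree. A class on $\cM_g$ is
tautological if and only if it extends to all Gorenstein curves. A class on
$\oM_{g,n}$ is tautological if and only if it extends to all curves carrying
a line bundle and a set of marked nodes. We also find the image of the Kirwan
map for the Hilbert scheme of pluricanonical curves.
\end{abstract}

\section{Introduction}

\subsection{A family of singular curves}

A {\em curve} is a proper complex Cohen--Macaulay scheme $C$ of pure
dimension~1 such that $H^0(\cO_C)=\C$. Its genus is $h^1(\cO_C)$. It may be
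reducible, non-reduced or non-smoothable.

A {\em base} is a smooth stack $B=[U/G]$, where $G$ is a linear algebraic
group and $U$ is a quasi-separated, not necessarily separated, algebraic
space of finite type. By $A^*(B)$ we mean either the rational Chow
ring~\cite{EG,Kresch} or the rational cohomology ring. All statements below
hold for both.

\begin{definition}
A {\em family} of type $(g,n,d)$ over a base $B$ consists of
\begin{enumerate}
\item a flat proper representable map $p\colon X\to B$ whose fibers are
curves of genus~$g$;
\item disjoint sections $\sigma_1,\dots,\sigma_n$ lying in the smooth locus
of~$p$;
\item a line bundle $L$ on $X$ of degree $d$ on the fibers.
\end{enumerate}
A {\em family with marked nodes} has in addition a closed substack
$\Sigma\subset X$ such that, locally near each point of $\Sigma$, we have
$X=\{xy=t\}$ with $t\in\cO_B$ and $\Sigma=\{x=y=0\}$.
\end{definition}

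Nothing is assumed about the singularities outside $\Sigma$. Some of them may
be nodes too.

\begin{definition}
A {\em characteristic class} of families of a given kind assigns to every
such family over every base $B$ an element of $A^j(B)$, for a fixed~$j$,
compatibly with pull-backs.
\end{definition}

Every cohomology class and every operational Chow class of the corresponding
moduli stack is a characteristic class in this sense.

\begin{example}\label{Ex:stable}
Fix once and for all an even integer $k\ge4$. Let $2g-2+n>0$ and
$d=k(2g-2+n)$. The universal curve over $\oM_{g,n}$ with $L=\olog^k$, where
$\olog=\omega_p(\sum\sigma_i)$, is a family of type $(g,n,d)$. Marking all
its nodes we get a family with marked nodes. Thus a characteristic class of
either kind has a {\em value on} $\oM_{g,n}$.
\end{example}

\subsection{Universal expressions: a motivation}

By Thom's theorem, the class of a singularity locus of a generic map is a
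universal polynomial in Chern classes. Kazarian, Lando and
Zvonkine~\cite{KLZ} obtained such expressions for versal families of maps
between curves with the non-isolated singularities of genus~0 stable maps.
For this they had to add to the Chern classes new basic classes, supported on
nodes and contracted components. In both results one first fixes the
admissible singularities and then finds enough classes to describe them. Here
we admit all singularities of curves and ask which classes are universal.

For vector bundles the corresponding question has a simple answer: every
characteristic class is a polynomial in Chern classes~\cite{Totaro}. For
curves the role of Chern classes is played by the tautological
classes~\cite{Mumford,FP}. These, however, are defined by a list of
generators, and are described informally as the classes that arise from
natural constructions~\cite{Vakil}. Compatibility with base change does not
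single them out, since every class on $\oM_{g,n}$ is a characteristic class
of {\em stable} curves, and there are non-tautological classes on
$\oM_{g,n}$ and on $\cM_g$~\cite{GP,vanZelm}. We show that it does single
them out once sufficiently singular curves are allowed.

\subsection{Basic classes}\label{Ssec:basic}

Every family has the classes
$$
\psi_i=c_1(\sigma_i^*\Omega_p),\qquad
\lambda_j=c_j\bigl((R^1p_*\cO_X)^\vee\bigr),\qquad
\kappa_a=\frac{p_*\bigl(c_1(L)^{a+1}\cap[X]\bigr)}{k^{a+1}}.
$$
The sheaf $R^1p_*\cO_X$ is a vector bundle commuting with base change,
because $H^0(\cO_C)=\C$ for all fibers. So these are characteristic classes.
On $\oM_{g,n}$ they take their usual values, with
$\kappa_a=p_*c_1(\olog)^{a+1}$.

Marked nodes provide further classes. Normalize a fiber $C$ at some of its
marked nodes. A nilpotent function on the result descends to $C$ and
therefore vanishes. Hence the connected components of the result are curves,
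and in a family where these nodes persist the Stein factorization is \'etale.
So the dual graph formed by the connected components and the chosen nodes is
locally constant.

Let $\Gamma$ be a stable graph with $m$ edges. Let $B_\Gamma$ parametrize the
fibers with $m$ chosen marked nodes and an identification of this dual graph
with~$\Gamma$. The map $j\colon B_\Gamma\to B$ is finite and unramified, and
is given locally by the vanishing of the parameters $t$ of the $m$ nodes. As
for stable curves, the rule $dx\otimes dy\mapsto t$ embeds its normal cone
into the rank~$m$ bundle $\bigoplus T_h\otimes T_{h'}$, where $T_h,T_{h'}$
are the tangent lines to the two branches at a node. This defines a Gysin map
$j^!$ commuting with base change~\cite{Manolache}.

\begin{definition}
For a monomial $\alpha$ in the $\kappa$- and $\psi$-classes of the connected
components, set $[\Gamma,\alpha]=j_*(\alpha\cap j^![B])$.
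\end{definition}

This is a characteristic class of families with marked nodes. For
$B=\oM_{g,n}$ the map $j$ is the gluing map
$j_\Gamma\colon\oM_\Gamma=\prod_v\oM_{g_v,n_v}\to\oM_{g,n}$. The classes
$j_{\Gamma*}\alpha$ span the {\em tautological ring} $R^*(\oM_{g,n})$,
see~\cite{GP}. It contains the $\lambda$-classes, and its restriction
$R^*(\cM_g)$ to smooth curves is generated by the
$\kappa$-classes~\cite{Mumford}.

\subsection{Main results}

The first theorem concerns families without marked nodes.

\begin{theorem}\label{Thm:plain}
A class in $A^*(\oM_{g,n})$ is the value of a characteristic class of
families of type $(g,n,d)$ if and only if it is a polynomial in the classes
$\kappa_a$, $\lambda_j$, $\psi_i$.
\end{theorem}

In particular, for $g\ge3$ the divisor of irreducible nodal curves in $\oM_g$
is not such a value. Marking nodes supplies exactly the missing classes.

\begin{theorem}\label{Thm:nodes}
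A class in $A^*(\oM_{g,n})$ is the value of a characteristic class of
families of type $(g,n,d)$ with marked nodes if and only if it is
tautological.
\end{theorem}

For smooth curves no auxiliary structure is needed. By a {\em Gorenstein
family} we mean a flat proper family of Gorenstein curves, without sections,
line bundle or marked nodes.

\begin{theorem}\label{Thm:Gor}
Let $g\ge2$. A class in $A^*(\cM_g)$ is the value of a characteristic class
of Gorenstein families of genus~$g$ if and only if it lies in $R^*(\cM_g)$.
\end{theorem}

Our last result concerns the construction of $\oM_g$ by invariant
theory~\cite{Gieseker}. Let $r=(2k-1)(g-1)$, and let $\Hilb$ be the entire
Hilbert scheme of subschemes of $\PP^{r-1}$ with the Hilbert polynomial of a
$k$-canonical curve. The bundle $p_*\omega^k$ defines a map
$\oM_g\to[\Hilb/{\rm GL}_r]$. The {\em Kirwan map} is the pull-back under
this map, in equivariant cohomology or in the equivariant operational Chow
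ring.

\begin{theorem}\label{Thm:Kirwan}
For $g\ge2$ and all sufficiently large even $k$, the image of the Kirwan map
is the subring of $A^*(\oM_g)$ generated by the $\kappa$- and
$\lambda$-classes.
\end{theorem}

\begin{remark}
Bad singularities are indispensable. Reduced curves with complete
intersection singularities form a smooth stack, so every algebraic cycle on
$\cM_g$ extends to it by taking the closure. By~\cite{vanZelm},
Theorem~\ref{Thm:Gor} would be false for $g=12$ if only these curves were
allowed.
\end{remark}

\begin{remark}
The theorems say nothing about relations between tautological classes. Nor do
they settle the question of Levine and Pandharipande~\cite{LP} whether all
Gromov--Witten classes are tautological in cohomology.
Theorem~\ref{Thm:nodes} only turns that question into an extension problem.
\end{remark}

The ``if'' parts of Theorems~\ref{Thm:plain} and~\ref{Thm:nodes} are
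contained in Section~\ref{Ssec:basic}. For the converse we degenerate all
fibers at once to cones over finite schemes, and compute on the space of
cones. The degeneration is Pinkham's~\cite{Pinkham}. The closest earlier work
is Polishchuk's~\cite{Pol}. He shows that the stack of reduced curves whose
marked points form an ample nonspecial divisor, with tangent vectors at these
points, contracts onto a Grassmannian of cones. We need the points of the
divisor to collide. The collisions are handled as in Kazarian's theory of
classifying spaces of multisingularities~\cite{Kaz,KL}. Rees algebras were
used as homotopies for finite schemes in~\cite{HJNTY}, and for oriented
Gorenstein ones in~\cite{HJNY}. For other results on moduli of arbitrarily
singular curves see~\cite{LSX,Bozlee}.

\section{Cones}

We will constantly use the following fact: given a family over
$B\times\Aff^1$, a characteristic class takes the same value on its
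restrictions to $B\times0$ and $B\times1$. We call such a family a
{\em homotopy}.

\subsection{The cone over a finite scheme}\label{Ssec:cones}

A finite scheme is {\em curvilinear} if it is a disjoint union of schemes
$\Spec\C[z]/(z^m)$.

\begin{definition}
A {\em cone datum} over $B$ consists of a finite flat map $e\colon D\to B$
with nonempty curvilinear fibers, a line bundle $N$ on $D$, and subbundles
$W_m\subset V_m=e_*N^m$ for $m\ge0$, such that
$$
W_0=\cO_B\cdot1,\qquad W_aW_b\subset W_{a+b},\qquad
W_m=V_m\ \text{ for }m\ge3.
$$
Its {\em cone} is $\Proj\cA[w]$, where $\cA=\bigoplus W_m$ and $\deg w=1$.
\end{definition}

The cone is flat and proper over $B$, and commutes with base change. It is
covered by two charts. The first is $\{w\ne0\}=\Spec\cA$; it contains the
{\em vertex} $\Spec W_0$. The second is the complement of the vertex. Since
$W_m=V_m$ for large $m$, this is $\Spec\bigoplus_{m\le0}V_m$, the total space
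of~$N$. The charts meet in $\Spec\widetilde\cA$, where
$\widetilde\cA=\bigoplus_{m\in\Z}V_m$.

The locus $w=0$ is the zero section of $N$. It is a Cartier divisor, again
denoted by $D$, and we put $L=\cO(D)$. The section $w$ trivializes $L$ at the
vertex. The fibers have no embedded points, because $\cA$ embeds into
$\widetilde\cA$ on each of them. The \v Cech complex of the two charts gives,
for $a\ge0$,
\begin{equation}\label{Eq:Cech}
H^0(L^a)=\bigoplus_{m\le a}W_m,\qquad H^1(L^a)=\bigoplus_{m>a}V_m/W_m.
\end{equation}
Thus the fibers are curves of genus $\sum_{m\ge1}{\rm rk}(V_m/W_m)$.

\begin{lemma}\label{Lem:Rees}
Let $p\colon X\to B$ be a flat proper family of curves. Let $D$ be a relative
effective divisor, ample on the fibers and lying in the smooth locus of~$p$.
Assume that $h^1(\cO(D))$ is the same on all fibers and that $h^1(\cO(mD))=0$
for $m\ge2$. Put
$$
N=\cO(D)|_D,\qquad \cR_m=p_*\cO(mD),\qquad W_m=\cR_m/\cR_{m-1},
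$$
with $\cR_{-1}=0$. This is a cone datum, and there is a homotopy equal to
$(X,\cO(D))$ for $t\ne0$ and to the cone for $t=0$.

Every section $\sigma$ of $X\setminus D$ extends to a section of the homotopy
that ends at the vertex. The canonical trivialization of $\sigma^*\cO(D)$
extends along it to the trivialization at the vertex.
\end{lemma}

\paragraph{Proof.}
By the assumptions, $\cR_m$ and $R^1p_*\cO(mD)$ are vector bundles commuting
with base change for $m\ge0$. For $m\ge1$ the exact sequence
\begin{equation}\label{Eq:W}
0\to W_m\to V_m\to R^1p_*\cO((m-1)D)\to R^1p_*\cO(mD)\to0
\end{equation}
shows that $W_m$ is a subbundle, equal to $V_m$ if $m\ge3$. Let
$\cR=\bigoplus\cR_m$ and let $s\in\cR_1$ be the canonical section. Then
$X=\Proj\cR$ and $\cR/s\cR=\cA$. The homotopy is
$$
\Proj\,\cR[t,w]/(s-tw),\qquad \deg t=0.
$$
Locally on $B$ the module $\cR$ is free over $\cO_B[s]$, so this family is
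flat. Its fibers are as stated. The locus $w=0$ equals $D\times\Aff^1$. It is
flat and is a Cartier divisor on each fiber, hence a relative Cartier
divisor, and it defines the line bundle.

Regard $f\in\cR_m$ as a function on $X\setminus D$. The formulas
$f\mapsto t^mf(\sigma)$, $w\mapsto1$ define the required section. The line
bundle is trivialized along it by~$w$. \qed

\subsection{Tails}\label{Ssec:tails}

The marked sections of a family are not allowed to reach the vertex. We keep
them away from it by placing them on rational tails. Call a family
{\em rigidified} if every $\sigma_i^*L$ is trivialized. The family of
Example~\ref{Ex:stable} is rigidified by taking residues.

Let $X\to B$ be a flat proper family of curves with a line bundle $L$. Let
$\sigma_i$ be any sections along which $L$ is trivialized; they may meet each
other and the singular points. Let $U_i$ be line bundles on $B$. The bundle
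$\PP(U_i\oplus\cO)$ has disjoint sections $0_i$ and $\infty_i$, with
cotangent line $U_i$ along $\infty_i$. To {\em attach tails} is to glue $0_i$
to $\sigma_i$ and to extend $L$ trivially. Away from the $\infty_i$ the new
structure sheaf is locally
$$
\cO_X\oplus\bigoplus_i y_i\,\cO_B[y_i],\qquad
y_iy_j=0\ \ (i\ne j),\qquad fy_i=f(\sigma_i)\,y_i\ \ (f\in\cO_X).
$$
We see that the result is flat, commutes with base change, and has as fibers
curves of the same genus. With the sections $\infty_i$ it is a rigidified
family.

If $X$ is itself a rigidified family, blow up $\sigma_i\times0$ in
$X\times\Aff^1$, take the strict transform of $\sigma_i\times\Aff^1$, and
pull back $L$. This is a homotopy from $X$ to $X$ with a tail at $\sigma_i$,
where $U_i=\sigma_i^*\Omega_p$.

\subsection{Classes of curvilinear schemes}\label{Ssec:curvilinear}

We will apply the following standard lemma three times.

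\begin{lemma}\label{Lem:strata}
Let a base $Y$ be partitioned into smooth locally closed strata
$Y_0,\dots,Y_l$ such that each $Z_i=\bigcup_{a\ge i}Y_a$ is closed. Suppose
that $j_i\colon\overline Y_i\to Y$ is a finite map from a base that restricts
over $Y\setminus Z_{i+1}$ to the embedding of $Y_i$. Suppose also that a
subspace $S_i\subset A^*(\overline Y_i)$ surjects onto $A^*(Y_i)$. Then
$A^*(Y)=\sum j_{i*}S_i$.
\end{lemma}

\paragraph{Proof.}
Take a class with support in $Z_i$. Over $Y\setminus Z_{i+1}$ it is the
push-forward of a class on $Y_i$; in cohomology this is the Thom isomorphism.
After subtracting an element of $j_{i*}S_i$ it comes, by excision, from a
class with support in $Z_{i+1}$. Now use induction on~$i$. \qed

\bigskip

Let $\cF_d$ be the stack of pairs $(D,N)$, where $D$ is curvilinear of
length~$d$ and $N$ is a line bundle. A generator of the algebra $V_0$ and a
generator of the module $V_1$ identify $D$ with the zero scheme of a monic
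polynomial and trivialize $N$. So the space of monic polynomials is open in
the bundle $V_0\oplus V_1$ and surjects onto $\cF_d$. Automorphisms act
faithfully on this bundle. Hence $\cF_d$ is a base.

Let $\widehat\cF_d\to\cF_d$ parametrize sections $x_1,\dots,x_d$ of $D$ such
that $D=x_1+\dots+x_d$ when $D$ is embedded into a smooth curve. This
condition does not depend on the embedding: it says that the $x_i$ form a
full set of sections~\cite[Theorem~1.10.1]{KM}. Over the space of monic
polynomials we just get the space of their ordered roots. Therefore
$\widehat\cF_d$ is a base, finite and flat of degree $d!$ over $\cF_d$, and
the loci $\Delta_{ij}=\{x_i=x_j\}$ are smooth divisors. Put
$\nu_i=x_i^*c_1(N)$. In what follows a hat denotes the pull-back of this
cover.

\begin{lemma}\label{Lem:generate}
The ring $A^*(\widehat\cF_d)$ is generated by the classes $\nu_i$ and
$\Delta_{ij}$. The same holds for a product of such stacks.
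\end{lemma}

\paragraph{Proof.}
Stratify $\widehat\cF_d$ by the partition $\rho$ of $\{1,\dots,d\}$ that
records which $x_i$ coincide. The closure $\Delta_\rho$ of a stratum is
smooth. It is the transversal intersection of the divisors $\Delta_{ij}$,
where $ij$ runs over the edges of a forest whose components are the blocks
of~$\rho$.

The stratum has a single point, so it is the classifying stack of the
automorphism group $G_\rho$ of $(D,N)$. This group is connected and solvable.
Hence $A^*(BG_\rho)$ is generated by the first Chern classes of characters.
Each block contributes the character of the fiber of $N$, whose class is
$\nu_i$. A block containing two elements $i,j$ also contributes the character
that rescales the local coordinate $z$. The same rescaling acts on the
equation $z(x_i)-z(x_j)$ of $\Delta_{ij}$, so its class is $\pm\Delta_{ij}$.
Now apply Lemma~\ref{Lem:strata}. For a product use the product
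stratification. \qed

\begin{lemma}\label{Lem:push}
Let $X\to B$ be a family of stable pointed curves, $K=c_1(\olog)$ and
$\kappa_a=p_*K^{a+1}$. Let $D$ be a relative effective divisor of degree $d$
that avoids the nodes and the marked sections. Assume that $[D]=\ell K+p^*h$
for an integer $\ell$ and a divisor class~$h$, and take $N=\cO(D)|_D$. Then
for every polynomial $f$ the push-forward of
$f(\nu_i,\Delta_{ij})\cap[\widehat B]$ to $B$ is a polynomial in $h$ and
the~$\kappa_a$.
\end{lemma}

\paragraph{Proof.}
The cover is a tower $\widehat B=B_d\to\dots\to B_0=B$ of finite flat maps,
where $B_{i+1}$ is the divisor $D-x_1-\dots-x_i$ in $X\times_BB_i$. Put
$K_i=x_i^*K$. Then $\nu_i=\ell K_i+h$. The map to $\widehat\cF_d$ factors
through the $d$th fiber power of the smooth locus of $p$, so
$\Delta_{ij}=x_j^*c_1(\cO(x_i))$. Finally $x_i^*c_1(\cO(x_i))=-K_i$.

Consider a polynomial in $h$, the $\kappa_a$, and the $K_j$, $\Delta_{jl}$
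with $j,l\le i+1$. It is the restriction to $B_{i+1}$ of a polynomial $f'$ on
$X\times_BB_i$ in $K$, the divisors $x_1,\dots,x_i$, and classes of the same
kind on $B_i$. Its push-forward to $B_i$ equals
$$
p_*\bigl((\ell K+h-x_1-\dots-x_i)\,f'\bigr).
$$
A monomial containing some $x_j$ is evaluated by restricting the other
factors to the section $x_j$. A monomial containing none is evaluated by
$p_*K^{a+1}=\kappa_a$. In both cases we get a polynomial of the same kind on
$B_i$, and we descend the tower. \qed

\bigskip

We will combine these lemmas with the following consequence of flat base
change. Let $q\colon\widehat\cZ\to\cZ$ be a finite flat map of bases,
$\varphi\colon B\to\cZ$ any map of bases, and $\gamma\in A^*(\cZ)$ a class
such that $q^*\gamma$ is algebraic. Then
\begin{equation}\label{Eq:average}
\varphi^*\gamma=\frac1{\deg q}\;q_*\bigl(q^*\gamma\cap[\widehat B]\bigr),
\qquad \widehat B=B\times_\cZ\widehat\cZ .
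\end{equation}

\section{Computations with characteristic classes}

\subsection{Proof of Theorem~\ref{Thm:plain}}

We prove a more general statement, which is needed for
Theorem~\ref{Thm:nodes}.

Let $\oM=\prod_v\oM_{g_v,n_v}$ be a finite product and $T$ a torus. Assume
either that all $n_v\ge1$, or that $\oM=\oM_g$ and $T$ is trivial. Over
$\oM\times BT$ take the universal curves with $L=\olog^k$. Attach tails at
some of the marked sections, using any line bundles on $\oM\times BT$. We get
a tuple of rigidified families. Denote by $u_i$ the $\psi$-classes of all its
marked sections.

\begin{proposition}\label{Prop:main}
Let $c$ be a characteristic class of tuples of rigidified families of these
types over a common base. Its value on this tuple is a polynomial in the
$u_i$ and in the $\kappa$- and $\lambda$-classes of the factors of~$\oM$.
\end{proposition}

With one factor, no torus and no tails this is Theorem~\ref{Thm:plain}. \qed

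\paragraph{Proof of the proposition.}
By the homotopy of Section~\ref{Ssec:tails} we may assume that every marked
section has a tail. This does not change the classes~$u_i$.

\paragraph{An affine base.}
Choose a smooth projective variety with a generically finite surjection onto
$\oM$. Multiply it by a product of large projective spaces approximating
$BT$. By Jouanolou's lemma~\cite{Jouanolou} the result carries a torsor under
a vector bundle whose total space $B$ is affine. The pull-back from
$\oM\times BT$ to $B$ is injective in the degree of $c$, so it suffices to
find the value of $c$ over~$B$.

\paragraph{A divisor avoiding the nodes.}
Let $X\to B$ be one of the stable families, taken without its tails. Let
$S\subset X$ be the union of the marked sections and the singular subscheme
of $p$. It is finite over $B$. The residue trivializes $\olog|_S$ up to a
sign. Since $k$ is even, it trivializes $L|_S$.

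Let $C$ be a fiber and $\widetilde C$ its normalization. The sections of $L$
vanishing on $S\cap C$ form the direct image of
$\omega_{\widetilde C}\otimes\olog^{k-1}$. This sheaf has no $H^1$, since
$\olog$ is ample. Hence $H^1(C,L)=0$ and $H^0(C,L)\to H^0(S\cap C,L)$ is
onto. The same argument gives $H^1(C,L^m)=0$ for all $m\ge1$. By Nakayama's
lemma $p_*L\to p_*(L|_S)$ is onto. As $B$ is affine, there is a section
$s\in H^0(X,L)$ equal to~1 on~$S$.

Every component of a stable curve meets $S$, unless the curve is smooth and
unmarked. So if $n_v\ge1$, the section $s$ vanishes on no component of a
fiber.

If $\oM=\oM_g$, choose a finite-dimensional space $U$ of sections generating
$p_*(I_S\otimes L)$, and consider the section $s+u$ over $B\times U$. It can
vanish on a component only if the fiber is smooth. Over smooth fibers $U$
generates $p_*L$. So this happens on a closed subset of codimension
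$(2k-1)(g-1)>3g-3$. Replace $B$ by its complement in $B\times U$. The
pull-back from $\oM_g$ remains injective.

In both cases $D=\{s=0\}$ is an ample relative divisor of degree
$d_v=k(2g_v-2+n_v)$. It avoids the nodes and the marked sections, and the
rigidification of $L=\cO(D)$ is given by~$s$.

\paragraph{Passing to cones.}
Let $\cZ_v\to\cF_{d_v}$ be the Grassmann bundle of subspaces $W_1\subset V_1$
of codimension $g_v$. Setting $W_m=V_m$ for $m\ge2$ we get a cone datum over
the whole of $\cZ_v$. Its cone has genus $g_v$ and degree $d_v$. Put
$$
\cZ=\prod_v\cZ_v\times(B\C^*)^{\sum n_v}.
$$
Attach $n_v$ tails at the vertex of the $v$th cone, using the universal line
bundles. We obtain a tuple of rigidified families over $\cZ$, and hence a
class $\gamma\in A^*(\cZ)$, the value of~$c$.

Apply Lemma~\ref{Lem:Rees} to each pair $(X,D)$ and attach the tails along
the extended sections. This is a homotopy from our tuple to the pull-back of
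the tuple of cones under a map $\varphi\colon B\to\cZ$. So the value we are
looking for is $\varphi^*\gamma$.

By Lemma~\ref{Lem:generate} and the Grassmann bundle formula, the pull-back
of $\gamma$ to $\widehat\cZ$ is a polynomial in the $\nu_i$, the
$\Delta_{ij}$, the $u_i$ and the Chern classes of the bundles $V_1/W_1$.
By~\eqref{Eq:W} we have $\varphi^*(V_1/W_1)=R^1p_*\cO_X$, whose Chern classes
are $\pm\lambda_j$. Formula~\eqref{Eq:average} and Lemma~\ref{Lem:push},
applied to each factor with $\ell=k$ and $h=0$, complete the proof. \qed

\subsection{Proof of Theorem~\ref{Thm:nodes}}

Let $c$ be a characteristic class of families with marked nodes. We first
write its value as a sum over graphs with unknown coefficients. Then we
determine each coefficient by comparing different markings of one family.

\subsubsection{A sum over graphs}

Let $\cN$ be the stack of connected nodal curves of genus $g$ with $n$
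distinct smooth marked points and an auxiliary ample line bundle $M$ of
degree~$d$. It is of finite type and is smooth over the stack of nodal
curves. Automorphisms act faithfully on $H^0(M^a)\oplus H^0(M^{a+1})$ for
large $a$, so $\cN$ is a base. This is the only purpose of $M$: we regard the
universal curve as a family with $L=\olog^k$.

Let $\cN^\sharp\to\cN$ parametrize the open and closed subsets of the
singular locus of the universal curve. This is a representable, \'etale,
non-separated map of finite type, so $\cN^\sharp$ is a base. Its points are
curves with a chosen subset of nodes. On a nearby curve the chosen nodes are
those of the subset that have not been smoothed. Thus $\cN^\sharp$ carries a
family with marked nodes, and we get a class $c^\sharp\in A^*(\cN^\sharp)$.

The locus $\cN_m\subset\cN^\sharp$ where exactly $m$ nodes are marked is
smooth of codimension $m$. Let $\cN_m^\sharp$ parametrize a point of
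$\cN^\sharp$ together with an $m$-element subset of its marked nodes. It is
smooth and has two maps
$$
\cN^\sharp\stackrel{J_m}{\longleftarrow}\cN^\sharp_m
\stackrel{r_m}{\longrightarrow}\cN_m .
$$
The map $J_m$ forgets the subset; it is finite and unramified. The map $r_m$
unmarks all nodes outside the subset; it is a retraction onto the open
substack $\cN_m$. By Lemma~\ref{Lem:strata},
\begin{equation}\label{Eq:decomp}
c^\sharp=\sum_mJ_{m*}r_m^*\beta_m\qquad\text{for some }
\beta_m\in A^*(\cN_m).
\end{equation}

Map $\oM_{g,n}$ to $\cN^\sharp$ by taking $M=\olog^k$ and marking all nodes.
This map is transversal to $J_m$. The fiber product is the disjoint union of
the stacks $[\oM_\Gamma/\Aut\,\Gamma]$ over the stable graphs with $m$ edges.
Hence the value of $c$ on $\oM_{g,n}$ equals
$$
\sum_\Gamma\frac1{|\Aut\,\Gamma|}\;j_{\Gamma*}\beta_\Gamma ,
$$
where $\beta_\Gamma$ is the pull-back of $\beta_m$ to $\oM_\Gamma$.

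\begin{lemma}\label{Lem:beta}
The class $\beta_\Gamma$ lies in the subring
$R_\Gamma\subset A^*(\oM_\Gamma)$ generated by the $\kappa$-, $\lambda$- and
$\psi$-classes of the factors.
\end{lemma}

The $\lambda$-classes are tautological, and gluing maps preserve tautological
classes. So the lemma implies Theorem~\ref{Thm:nodes}. \qed

\subsubsection{Proof of the lemma}

Let $E$ be the set of edges of $\Gamma$. Let $T=(\C^*)^E$ act on $\Aff^E$ by
rescaling the coordinates $t_e$. Put
$$
B=\oM_\Gamma\times[\Aff^E/T],\qquad v_e=[t_e=0].
$$
Then $A^*(B)$ is the polynomial ring in the $v_e$ over $A^*(\oM_\Gamma)$.
Restriction to the closed substack $\oM_\Gamma\times BT$ is an isomorphism.
Restriction to the open substack $\oM_\Gamma$ sets all $v_e=0$.

Pull back to $B$ the universal curves of the vertices. For every edge
$e=\{h,h'\}$ blow up the sections $\sigma_h$ and $\sigma_{h'}$ over the
divisor $t_e=0$, and glue their strict transforms together. We get a family
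of nodal curves over $B$ with a persistent node for each $e\in E$. The
cotangent classes of its two branches are $\psi_h+v_e$ and $\psi_{h'}+v_e$.
So the line of smoothings of this node has first Chern class
$$
\varepsilon_e=-\psi_h-\psi_{h'}-2v_e .
$$
The bundle $\olog$ of this family is pulled back from the stable family.

Define $M$ on the curves of the vertices as $\olog^k$ twisted by minus the
sum of the exceptional divisors. On the strict transforms of both $\sigma_h$
and $\sigma_{h'}$ it restricts to $\cO(-\{t_e=0\})$, so it descends to the
glued family. It has degree~1 on each exceptional line. On any other
component, of geometric genus $g'$ with $n'$ special points, its degree is at
least $k(2g'-2+n')-n'$. This is positive because $k\ge4$. Thus $M$ is ample,
and over the open substack $\oM_\Gamma$ it equals $\olog^k$.

For $I\subset E$ let $f_I\colon B\to\cN_{|I|}\subset\cN^\sharp$ be the map
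obtained by marking the persistent nodes in $I$ and no others. The fiber
product of $f_I$ and $J_m$ consists of one copy of $B$ for each $m$-element
subset of $I$. The excess intersection formula applied to~\eqref{Eq:decomp}
gives
$$
f_I^*c^\sharp=\sum_{I'\subset I}\;
f_{I'}^*\beta_{|I'|}\prod_{e\in I'}\varepsilon_e .
$$
By inclusion--exclusion,
\begin{equation}\label{Eq:Moebius}
f_E^*\beta_{|E|}\prod_{e\in E}\varepsilon_e
=\sum_{I\subset E}(-1)^{|E|-|I|}\,f_I^*c^\sharp .
\end{equation}

Any tuple of rigidified families indexed by the vertices can be glued
according to $\Gamma$; the rigidifications serve to glue the line bundles.
Marking the nodes in $I$ and applying $c$ defines a characteristic class of
such tuples. Over $\oM_\Gamma\times BT$ our tuple consists of stable curves
with tails. So Proposition~\ref{Prop:main} shows that the right-hand side
of~\eqref{Eq:Moebius} is a polynomial in the $v_e$ with coefficients
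in~$R_\Gamma$.

Up to the factor $-2$, the class $\varepsilon_e$ is a monic polynomial in
$v_e$ with coefficients in $R_\Gamma$. Division by a monic polynomial is
unique and does not leave the ring of coefficients. Dividing successively by
all the $\varepsilon_e$, we see that $f_E^*\beta_{|E|}$ has coefficients in
$R_\Gamma$ too. Its constant term is $\beta_\Gamma$. \qed

\subsection{Proof of Theorem~\ref{Thm:Gor}}

The dualizing sheaf of a Gorenstein family is a line bundle. Therefore the
classes $p_*c_1(\omega_p)^{a+1}$ are characteristic, which proves the ``if''
part. For the converse we need cones that are Gorenstein.

\subsubsection{Gorenstein cones}

Put $d=2g-2$. Let $\cQ$ be the stack of quadruples $(D,N,H,\tau)$, where
$(D,N)\in\cF_d$, $H$ is a line, and $\tau\colon V_2\to H$ is a linear map
such that the form $\tau(ab)$ on $V_1$ is nondegenerate. It is open in a
vector bundle over $\cF_d\times B\C^*$. Let $\cG\to\cQ$ be the bundle of
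maximal isotropic subspaces $W_1\subset V_1$. Setting $W_2=\ker\tau$ we get a
cone datum over the base~$\cG$.

The next lemma is a form of the known relation between Gorenstein and
self-associated finite schemes, cf.~\cite{EP}.

\begin{lemma}
The cone over $\cG$ is a Gorenstein family of genus $g$.
\end{lemma}

\paragraph{Proof.}
By~\eqref{Eq:Cech} the genus is $(g-1)+1$. Away from the vertex a fiber is a
line bundle over a curvilinear scheme, hence Gorenstein. The canonical module
of $\cA$ is the graded dual of the local cohomology $\widetilde\cA/\cA$ at
the vertex. Trivializing $N$ shows that $\tau$ pairs $V_m$ and $V_{2-m}$
perfectly for all~$m$. So the canonical module is, up to a shift, the
annihilator of $\cA$ in $\widetilde\cA$. With $W_m=0$ for $m<0$ we have
$W_m^\perp=W_{2-m}$ for all $m$. Hence this annihilator is $\cA$ itself. \qed

\bigskip

Let $\EE$ be the Hodge bundle, $\pi\colon P=\PP(\EE)\to\cM_g$ the space of
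lines in it, $H=\cO_P(1)$ and $h=c_1(H)$. Over $P$ we have the universal
canonical divisor $D$, with $\cO(D)=\omega\otimes H$. It satisfies the
assumptions of Lemma~\ref{Lem:Rees}.

For $m=2$ the connecting map in~\eqref{Eq:W} is a map $\tau\colon V_2\to H$
with kernel $W_2$. At the point given by a differential $\eta$, it sends $f$
to the sum of residues of $f\eta$. If locally $\eta=z^m\,dz$, then
$\tau(z^{-a}z^{-b})=\delta_{a+b,m+1}$ for $1\le a,b\le m$. So the form on
$V_1$ is nondegenerate. The subbundle $W_1=(\EE\otimes H)/\cO$ has rank $g-1$
and satisfies $W_1W_1\subset W_2$, so it is maximal isotropic.

We have obtained a map $\varphi\colon P\to\cG$, and the homotopy of
Lemma~\ref{Lem:Rees} is a Gorenstein family. Let $\alpha\in A^*(\cM_g)$ and
$\gamma\in A^*(\cG)$ be the values of a characteristic class. Then
\begin{equation}\label{Eq:alpha}
\pi^*\alpha=\varphi^*\gamma,\qquad
\alpha=\pi_*\bigl(h^{g-1}\varphi^*\gamma\bigr).
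\end{equation}

\subsubsection{Classes of Gorenstein cones}

Maximal isotropic subspaces come in two families. Hence
$\widehat\cG\to\widehat\cQ$ factors through an \'etale double cover
$\cQ'\to\widehat\cQ$. The map $\widehat\cG\to\cQ'$ is a bundle of flag
varieties of a connected reductive group, with Levi subgroup
${\rm GL}(W_1)\times\C^*$. With rational coefficients, the ring of such a
bundle is generated over that of its base by the characteristic classes of
the Levi subgroup. See~\cite{Vistoli} for Chow rings; in cohomology this is
the Leray--Hirsch theorem. So $A^*(\widehat\cG)$ is generated over
$A^*(\cQ')$ by the Chern classes of~$W_1$.

Stratify $\widehat\cQ$ by the partitions $\rho$, as in
Lemma~\ref{Lem:generate}. Two nondegenerate maps $\tau$ differ by a unit of
$\cO_D$, and every unit is a square. So each stratum again has a single
point. Each component of its preimage in $\cQ'$ is therefore the classifying
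stack of a closed subgroup of $G_\rho\times\C^*$. Such a subgroup is an
extension of a subgroup of the maximal torus by a unipotent group. Hence the
ring of this component is generated by $\nu_i$, $\Delta_{ij}$ and~$h$.

Suppose that $\rho$ has a block of odd size. Multiply $N$ by $-1$ on the
corresponding component of $D$. This automorphism preserves $\tau$ and has
determinant $-1$ on $V_1$, so it exchanges the two families. The preimage of
the stratum in $\cQ'$ is then connected. The class of its closure is a
product of the $\Delta_{ij}$.

Suppose now that all blocks have even size. Then $D=2D'$ over the whole of
$\Delta_\rho$. The sections of $N$ vanishing on $D'$ form a maximal isotropic
subbundle $\Lambda\subset V_1$. So the preimage of $\Delta_\rho$ splits into
two smooth components $\Delta_\rho^\pm$, according to the parity of
$\dim(W_1\cap\Lambda)$. Choose a {\em pairing} $\rho'$, that is, a partition
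into pairs, refining $\rho$. Then $[\Delta_\rho^\pm]$ is the product of
$[\Delta_{\rho'}^\pm]$ and some of the $\Delta_{ij}$.

By Lemma~\ref{Lem:strata}, the pull-back of $\gamma$ to $\widehat\cG$ has the
form
\begin{equation}\label{Eq:gamma}
f+\sum_{\text{pairings }\rho}
\bigl(f_\rho^+[\Delta_\rho^+]+f_\rho^-[\Delta_\rho^-]\bigr),
\end{equation}
where $f$ and $f_\rho^\pm$ are polynomials in $\nu_i$, $\Delta_{ij}$, $h$ and
the Chern classes of~$W_1$.

\subsubsection{The push-forward to $\cM_g$}

Substitute~\eqref{Eq:gamma} into~\eqref{Eq:average} and~\eqref{Eq:alpha}.
Over $P$ the Chern classes of $W_1$ are polynomials in $h$ and the
$\lambda_j$.

\paragraph{The first term.}
By Lemma~\ref{Lem:push} with $\ell=1$, the term $f$ gives a polynomial in
$h$, $\kappa_a$, $\lambda_j$ on $P$. Powers of $h$ push forward to Segre
classes of $\EE$. So this term contributes a tautological class to $\alpha$.

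\paragraph{The terms with double zeros.}
Let $Q^\pm\subset\widehat P$ be the preimage of $\Delta_\rho^\pm$ for a
pairing $\rho$. Keeping one point from each pair, we identify it with a
closed subset of the fiber power $\cC^{g-1}$ of the universal curve. This
subset consists of the tuples whose sum $D'$ is a theta characteristic of a
given parity, because $W_1\cap\Lambda=H^0(\cO(D'))/\C$.

We use three known facts about holomorphic differentials.
\begin{itemize}
\item Differentials with $m$ distinct zeros of prescribed orders, taken up to
scale, form a space of dimension $2g-2+m$, see~\cite{KZ}.
\item The space of differentials with $g-1$ unordered double zeros has at
most one component of each parity~\cite{KZ}.
\item For each parity, the closure in $\oM_{g,g-1}$ of the locus where the
marked points are the double zeros of a differential has a tautological class
in the Chow ring. The sum of the two classes is tautological
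by~\cite[Theorem~3]{Sauvaget}, and their difference
by~\cite[Theorem~1.1]{HPS}.
\end{itemize}

The class $[\Delta_\rho^\pm]\cap[\widehat P]$ is supported on $Q^\pm$ and has
dimension $(4g-4)-(g-1)=3g-3$. By the first fact it is a unique linear
combination of the components of $Q^\pm$ on which the $g-1$ points are
generically distinct. This combination is invariant under permutations of the
pairs. By the second fact these permutations act transitively on the
components. So our class is a multiple of the image, under the birational map
to $\cC^{g-1}$, of the class in the third fact restricted over $\cM_g$.

It remains to see that $h^{g-1}f_\rho^\pm$ comes from a tautological class on
$\cC^{g-1}$. We have $\nu_i=K_i+h$. Restricting the isomorphism
$\cO(\sum x_j)=\omega\otimes H$ to the section $x_1$ gives
$$
h=-2K_1+\sum_{j>1}\Delta_{1j}.
$$
If $i,j$ belong to the same pair, then $\Delta_{ij}=-K_i$ on $Q^\pm$. So
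$h^{g-1}f_\rho^\pm$ is a polynomial in the $K_i$, the diagonals of
$\cC^{g-1}$ and the $\lambda_j$. The pull-backs of these classes extend to
tautological classes on $\oM_{g,g-1}$. Tautological classes are closed under
products and forgetful push-forwards. Hence these terms also contribute
elements of $R^*(\cM_g)$, and $\alpha$ is tautological. \qed

\subsection{Proof of Theorem~\ref{Thm:Kirwan}}

For large $m$ the direct image of $\cO(m)$ from the universal subscheme is an
equivariant vector bundle on $\Hilb$. It pulls back to $p_*\omega^{km}$. By
the Grothendieck--Riemann--Roch formula, ${\rm ch}_a(p_*\omega^{km})$ is a
polynomial in $m$. Its coefficient of $m^{a+1}$ is
$k^{a+1}\kappa_a/(a+1)!$, and for $a\ge1$ its constant term is
$-{\rm ch}_a(\EE^\vee)$. So the image of the Kirwan map contains all
$\kappa$- and $\lambda$-classes.

Now take $k$ so large that $\bigoplus_mH^0(C,\omega^{km})$ is generated in
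degree~1 for every stable curve $C$ of genus $g$. An equivariant class on
$\Hilb$ has a value on every family of type $(g,0,d)$ such that $L$ is very
ample and $H^1(L)=0$ on all fibers. These two conditions are open. They hold
along the homotopy used in Proposition~\ref{Prop:main}, by~\eqref{Eq:Cech}
and because $\cA=\cR/s\cR$ is generated in degree~1.

Thus that proof produces a class $\gamma$ on an open substack
$\cZ^\circ\subset\cZ$ containing the image of $\varphi$. It suffices to
extend $\gamma$ to $\cZ$, since the rest of the proof applies to any class
on~$\cZ$.

In the Chow ring we extend by taking closures. In cohomology we use
weights~\cite{Deligne}. The group $H^j_{{\rm GL}_r}(\Hilb)$ is the $j$th
cohomology of a projective scheme, namely of a bundle with fiber $\Hilb$ over
a large Grassmannian. So its weights are at most $j$. Hence $\gamma$ lies in
the lowest weight part of $H^j(\cZ^\circ)$. This part comes from $H^j(\cZ)$,
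because $\cZ$ is smooth. \qed

\section{Appendix: sample computations}

\subsection{Classes of colliding zeros}

Take $[D]=kK$, and write $\langle f\rangle$ for the push-forward of
$f\cap[\widehat B]$ divided by $d!$. Let $\Delta_I$ be the locus where the
$x_i$ with $i\in I$ coincide. The procedure of Lemma~\ref{Lem:push} gives:

\begin{itemize}

\item $\displaystyle
\Bigl\langle\sum_i\nu_i^a\Bigr\rangle=k^{a+1}\kappa_a$

\item $\displaystyle
\Bigl\langle\sum_{|I|=m+1}\Delta_I\Bigr\rangle
=\frac{k(k+1)\cdots(k+m)}{(m+1)!}\,\kappa_m$

\item $\displaystyle
\Bigl\langle\sum_{i<j}\Delta_{ij}^2\Bigr\rangle
=-\frac{k(k+1)}2\,\kappa_2$

\item $\displaystyle
\Bigl\langle\sum\Delta_I\Delta_J\Bigr\rangle
=\frac{k^2(k+1)^2}8\,\kappa_1^2-\frac{k(k+1)(2k+3)}4\,\kappa_2$,

where the sum is over unordered couples of disjoint pairs $I,J$.

\end{itemize}

The product in the second line is the analog of the product
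$\prod(r\psi-\xi)$ in~\cite[Theorem~1]{KLZ}. The correction terms found there
are absent here because $D$ avoids the nodes.

\subsection{Determinants of direct images}

Consider the characteristic class $c_1(\det Rp_*L^m)$ for $m\ge1$.
By~\eqref{Eq:Cech} its value on the cones over $\cZ$ is
$\lambda_1+\sum_{a=1}^mc_1(V_a)$. On $\widehat\cZ$ we have
$c_1(V_a)=a\sum_i\nu_i-\sum_{i<j}\Delta_{ij}$. So its value on $\oM_{g,n}$ is
$$
\lambda_1+\frac{m(m+1)}2\,k^2\kappa_1-m\,\frac{k(k+1)}2\,\kappa_1
=\lambda_1+\binom{km}2\kappa_1 ,
$$
in agreement with Mumford's formula.

\end{document}
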